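\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ep}{\varepsilon}
\newcommand{\bl}{{\langle \ell\rangle}}
\newcommand{\wt}{\widetilde}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title[Modified scattering and lifetime of Coulomb condensates]
{On the modified scattering and the lifetime of the condensate for $3$-d mean field bosons with Coulomb potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

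\begin{abstract}
We ask for how long the solution of the $N$-boson problem
$$
i\partial_t\Psi=-\frac12\sum_j\Delta_j\Psi+\frac{\lambda}{N-1}\sum_{i<j}|x_i-x_j|^{-1}\Psi,\qquad \Psi(0)=u_0^{\otimes N},\quad x_j\in\R^3,
$$
follows the Hartree equation. For short-range potentials the approximation can be uniform in time \cite{KP, DL, NRS}. We prove that in the Coulomb case it becomes uniform in time after a logarithmic pair phase is removed. This holds for data of any size if $\lambda>0$, and for either sign of $\lambda$ if the Hartree solution decays at the linear rate. In both cases the condensation of $\Psi$ itself is incomplete when $\log t\sim\sqrt N$ and absent when $\log t\gg\sqrt N$. Under the decay assumption the Hartree approximation holds if and only if $\log t=o(\sqrt N)$, and at the threshold the limit is the Hartree solution with a Gaussian random phase.
\end{abstract}

\maketitle

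\section{Introduction}
The Hartree equation with Coulomb potential models a large number of charged or gravitating bosons which occupy a single one-particle state \cite{He, EY}. Each particle is supposed to feel only the average field of the others. This paper is about the length of time for which such a description is correct. The microscopic model is the Cauchy problem
\begin{equation}\label{nbody}
\begin{cases}
i\partial_t\Psi=-\frac12\sum_{j=1}^N\Delta_j\Psi+\frac{\lambda}{N-1}\sum_{i<j}V(x_i-x_j)\Psi\;\;\mbox{in}\;\;\R^{1+3N},\\
\Psi(0)=u_0^{\otimes N},
\end{cases}
\end{equation}
where $V=|x|^{-1}$ and $\lambda\in\R\setminus\{0\}$. We always assume that $u_0\in H^2(\R^3)$, $|x|^2u_0\in L^2$ and $\|u_0\|_{L^2}=1$. The effective equation is
\begin{equation}\label{hartree}
i\partial_tu=-\tfrac12\Delta u+\lambda(V*|u|^2)u,\qquad u(0)=u_0.
\end{equation}

We write $P_f=|f\rangle\langle f|$. For $F\in L^2(\R^{3N})$, let $\gamma_F^{(k)}$ be the partial trace of $P_F$ over the last $N-k$ particles. The largest eigenvalue $\|\gamma_F^{(1)}\|$ is the condensate fraction. We say that \emph{the Hartree approximation holds at the times $t_N$} if
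\begin{equation}\label{mf}
\lim_{N\to\infty}\Tr\big|\gamma^{(k)}_{\Psi(t_N)}-P_{u(t_N)}^{\otimes k}\big|=0\quad\mbox{for every }k.
\end{equation}
This is well known for bounded $t_N$.

For large times it is better to use the velocity $y=x/s$, where $s=1+t$. With the unitary map $\mathcal T_sf(x)=s^{-3/2}e^{i|x|^2/2s}f(x/s)$, set $u(t)=\mathcal T_sw(s)$ and $\Psi(t)=\mathcal T_s^{\otimes N}W(s)$. Then for $s\ge1$
\begin{align}
i\partial_sw&=hw,\qquad h=-\frac1{2s^2}\Delta+\frac\lambda s\Phi,\quad \Phi=V*\sigma,\quad\sigma=|w|^2,\label{w}\\
i\partial_sW&=-\frac1{2s^2}\sum_j\Delta_jW+\frac{\lambda}{s(N-1)}\sum_{i<j}V(y_i-y_j)W,\label{W}
\end{align}
with $w(1)=w_0:=e^{-i|y|^2/2}u_0\in H^2$ and $W(1)=w_0^{\otimes N}$. Neither \eqref{mf} nor the condensate fraction changes if $(\Psi,u)$ is replaced by $(W,w)$.

\begin{rk}
Let us review what is known about the time dependence in \eqref{mf}.

$(1)$ For the Coulomb potential the limit at fixed time is due to Erd\H os and Yau \cite{EY}. The rates $e^{Ct}N^{-1/2}$ and $e^{Ct}N^{-1}$ were obtained in \cite{RS, KP} and \cite{CLS}, respectively. They give \eqref{mf} for $t_N\le c\log N$. Lee \cite{Le} used the decay of small solutions of \eqref{hartree} to obtain sub-exponential constants. In the Coulomb case the coefficient in Gronwall's inequality is then of size $1/t$, so arguments of this type reach $t_N\le N^c$.

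$(2)$ When that coefficient is integrable, the mean field limit is uniform in time \cite{KP, DL}. For repulsive potentials in $C_0^2$, Nam, Rademacher and Soffer \cite{NRS} showed that even the norm approximation of \cite{LNS} is uniform in time. These theorems do not cover the Coulomb potential.

$(3)$ Each of \eqref{nbody} and \eqref{hartree} has a long-range scattering theory. For \eqref{nbody} with fixed $N$ see \cite{Do, De}. For small solutions of \eqref{hartree} see \cite{HN, KaP, PX}, and for other dispersion relations see \cite{Pu, CHY}. Recently Xie \cite{Xi} proved modified scattering in $L^2$ for large solutions of \eqref{hartree} with $\lambda>0$. We know of no result in the literature which connects the two scattering theories as $N\to\infty$.
\end{rk}

We work under either of the following assumptions.
\begin{itemize}
\item[(R)] $\lambda>0$. The sizes of $\lambda$ and $u_0$ are not restricted.
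\item[(D)] $\lambda\ne0$ and $\sup_{t\ge0}(1+t)^{3/2}\|u(t)\|_{L^\infty}<\infty$, that is, $\sup_{s\ge1}\|w(s)\|_{L^\infty}<\infty$.
\end{itemize}
By \cite{HN}, (D) holds for every $u_0$ when $|\lambda|$ is small enough. Smallness is not used otherwise. Define
\begin{equation}\label{theta}
\begin{gathered}
v_s(y)=(|y|^2+s^{-1/3})^{-1/2},\qquad\theta(s,y)=\lambda(\log s)\,v_s(y),\\
\Theta=\frac1{N-1}\sum_{i<j}\theta(s,y_i-y_j),
\end{gathered}
\end{equation}
and the modified profiles
$$
G=e^{i\Theta}W,\qquad g=e^{i\theta*\sigma}w.
$$
Under (R) or (D), $g(s)$ converges in $L^2$ to the scattering state $w_+$ of the Hartree solution (Corollary \ref{onebody}). We put $\sigma_+=|w_+|^2$ and $\Phi_+=V*\sigma_+$. Here are the main results.

\begin{thm}[Modified scattering, uniformly in $N$]\label{main1}
Assume {\rm(R)} or {\rm(D)}. Then for every $k$
\begin{equation}\label{uniform}
\lim_{N\to\infty}\;\sup_{s\ge1}\;\Tr\big|\gamma^{(k)}_{G(s)}-P_{g(s)}^{\otimes k}\big|=0.
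\end{equation}
In particular, $\gamma^{(k)}_{G(s)}\to P_{w_+}^{\otimes k}$ in trace norm when $N$ and $s$ tend to infinity in any manner. Also, the $k$-particle marginal of $|\Psi(t)|^2$ differs from $(|u(t)|^2)^{\otimes k}$ by $o(1)$ in $L^1$, uniformly in $t\ge0$.
\end{thm}

\begin{thm}[Lifetime of the condensate]\label{main2}
Assume {\rm(R)} or {\rm(D)}. Let $t_N\ge0$ and $s_N=1+t_N$, and suppose that $N^{-1/2}\log s_N\to\tau\in[0,\infty]$.

$(1)$ If $\tau>0$, then $\limsup\|\gamma^{(1)}_{\Psi(t_N)}\|<1$. If $\tau=\infty$, then $\|\gamma^{(1)}_{\Psi(t_N)}\|\to0$.

$(2)$ The approximation \eqref{mf} holds under {\rm(D)} if $\tau=0$. It holds under {\rm(R)} if $t_N\le N^A$, where $A$ is any fixed number.

$(3)$ Under {\rm(D)} there is a continuous real Gaussian field $X$ on $\R^3$ of mean zero, depending only on $\lambda$ and $u_0$, such that if $0<\tau<\infty$, then for every $k$
\begin{equation}\label{random}
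\Tr\Big|\gamma^{(k)}_{W(s_N)}-\E\,P^{\otimes k}_{e^{-i\lambda\tau X}w(s_N)}\Big|\to0.
\end{equation}
Moreover, $\E|X(y)-X(y')|^2$ is comparable to the variance of $V(y-\cdot)-V(y'-\cdot)$ with respect to $\sigma_+$.
\end{thm}

The theorem holds equally along subsequences. Hence, under (D), \emph{the Hartree approximation holds at the times $t_N$ if and only if $\log(1+t_N)=o(\sqrt N)$.}

The starting point is the method of Cho, Hwang and Yang \cite{CHY}, which builds on \cite{KaP, Pu}. They split the Coulomb interaction at a time-dependent size of the momentum transfer. The part with small transfer is, to leading order, multiplication by a real function of the velocity, and an integrating factor removes it. What remains is integrable in time. We apply this splitting to every pair of particles in \eqref{nbody}. In the original variables $s^{-1}v_s(x/s)=(|x|^2+s^{5/3})^{-1/2}$, so \eqref{theta} retains the transfers of size at most $s^{-5/6}$. For fixed $N$, $\Theta$ is a regularization of Dollard's phase \cite{Do}. The point is that the remainder is integrable \emph{uniformly in $N$}, although there are $N^2$ pairs and the conjugation creates three-body terms.

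The scale $\sqrt N$ can be guessed from \eqref{theta}. A particle of velocity $y$ acquires the phase $\lambda N^{-1}\sum_jV(y-y_j)\log s$, and the Hartree equation keeps only its mean. The velocities $y_j$ freeze as $s\to\infty$, so the fluctuation of this phase is of size $N^{-1/2}\log s$. This resembles the phase diffusion predicted for trapped condensates in \cite{LY}. For large data we have no central limit theorem. There we use the Galilean symmetry instead: the fluctuation of the mean velocity alone destroys the condensate.

Several other known tools enter. These are the counting of excitations \cite{KP}, the excitation map and quadratic dynamics \cite{LNSS, LNS, GV}, and Hoeffding's decomposition \cite{Ho}. The use of the pseudoconformal bound against a fixed test function comes from \cite{TY}. Central limit theorems at fixed time are proved in \cite{BKS}.

\begin{rk}
Under (D) we obtain more than \eqref{uniform}, namely an approximation of $\Psi(t)$ in norm with error $O(N^{-1/18})$ for all $t\ge0$ (Proposition \ref{norm}). We have not optimized this exponent or the one in \eqref{theta}.
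\end{rk}

\begin{rk}
Under (R) alone we obtain no rate in \eqref{uniform}, and we do not decide whether \eqref{mf} holds when $\log N\ll\log t_N\ll\sqrt N$. For $\lambda<0$ some assumption of dispersion is needed even to define $w_+$, because \eqref{hartree} has standing waves.
\end{rk}

Section 2 contains the global theory and the a priori bounds. Section 3 gives the decay estimates for the remainder and for the one-body flow. In Section 4 we prove the norm approximation by energy estimates weighted with the number of excitations. Theorems \ref{main1} and \ref{main2} are proved in Sections 5 and 6. The appendix collects four lemmas on many-particle operators.

{\it Notation}.

\noindent$\bullet$ $\ell=\log s$, $\langle a\rangle=(1+|a|^2)^{1/2}$, $\ep(s)=s^{-26/25}$ and $\ep_1(s)=\bl^3\ep(s)$. Both $\ep$ and $\ep_1$ are integrable on $[1,\infty)$.

\noindent$\bullet$ $\|\cdot\|$ is a Hilbert space norm or an operator norm. Inner products are linear in the second entry. Subscripts such as $A_j$, $B_{ij}$ show the particles on which an operator acts.

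\noindent$\bullet$ $p=P_{w(s)}$, $q=1-p$ and $\cN=\sum_jq_j$. For a symmetric unit vector $F$ and a unit vector $f$ one has $\|F-P_f^{\otimes k}F\|^2\le k\|(1-P_f)_1F\|^2$, and therefore
\begin{equation}\label{trace}
\Tr|\gamma_F^{(k)}-P_f^{\otimes k}|\lesssim\sqrt k\,\|(1-P_f)_1F\|.
\end{equation}

\noindent$\bullet$ A function of several variables is \emph{centered} if its integral against $\sigma$ in any one variable vanishes. For even $f$, the function
$$
\wt f(x,y)=f(x-y)-f*\sigma(x)-f*\sigma(y)+\textstyle\int(f*\sigma)\sigma
$$
is centered, and
\begin{equation}\label{center}
\frac1{N-1}\sum_{i<j}f(y_i-y_j)=\frac1{N-1}\sum_{i<j}\wt f_{ij}+\sum_jf*\sigma(y_j)-\frac N2\int(f*\sigma)\sigma.
\end{equation}
We set $\wt\Theta=(N-1)^{-1}\sum_{i<j}\wt\theta_{ij}$.

\noindent$\bullet$ $Q$ is the orthogonal projection onto $\fh=\{w_0\}^\perp$. The bosonic Fock space over $\fh$ is $\cF=\cF(\fh)$. Its number operator is also written $\cN$, and $\phi(f)=a^*(f)+a(f)$. The map
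$$
J_N\xi=\sum_{n\le N}\frac{a^*(w_0)^{N-n}}{\sqrt{(N-n)!}}\,\xi_n
$$
is unitary from $\{\cN\le N\}\subset\cF$ onto the symmetric subspace of $L^2(\R^{3N})$ \cite{LNSS}.

\noindent$\bullet$ Constants may depend on $\lambda$ and $u_0$, but never on $N$ or $s$.

\section{Global Well-posedness}
Let $M(s)=\|V^2*\sigma(s)\|_{L^\infty}^{1/2}$. Hardy's inequality gives $M\le2\|\nabla w\|$, and (D) gives $M\lesssim1$.

\begin{thm}\label{GW}
$(1)$ Both $w$ and $W$ belong to $C([1,\infty);H^2)\cap C^1([1,\infty);L^2)$. The operators $h(s)$ generate a unitary propagator $\cU(s)$, with $\cU(1)=1$, which preserves $H^2$.

$(2)$ Under {\rm(R)},
\begin{equation}\label{pc}
\|\nabla_1W(s)\|^2+\|\nabla w(s)\|^2\lesssim s,\qquad\int_1^\infty s^{-2}\|\nabla w(s)\|^2\,ds<\infty.
\end{equation}

$(3)$ For either sign of $\lambda$,
\begin{equation}\label{pickl}
\|q_1W(s)\|^2\le\frac1N\exp\Big(C\int_1^s\|\nabla w(r)\|\,\frac{dr}r\Big).
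\end{equation}
\end{thm}

\begin{proof}
These facts are essentially standard. The potential in \eqref{nbody} is $\Delta$-bounded with relative bound zero. Hence the flow acts continuously on $\{F\in H^2:|x|^2F\in L^2\}$ by \cite{RaS}, which gives the regularity of $W$. Equation \eqref{w} is solved locally in $H^2$ by contraction, and $\|\Phi w\|_{H^2}\le C(\|w\|_{H^1})\|w\|_{H^2}$. Differentiation gives
\begin{align*}
\frac d{ds}\Big(\frac{\|\nabla w\|^2}{s}+\lambda\int\Phi\sigma\Big)&=-\frac{\|\nabla w\|^2}{s^2},\\
\frac d{ds}\Big(\frac{\|\nabla_1W\|^2}{s}+\lambda\langle W,V(y_1-y_2)W\rangle\Big)&=-\frac{\|\nabla_1W\|^2}{s^2}.
\end{align*}
Since $\int\Phi\sigma\le2\|\nabla w\|$, the first identity bounds $\|w\|_{H^1}$ on bounded intervals, so $w$ is global. Multiplication by $\Phi(s)$ is norm continuous on $L^2$ and $H^2$, and the Dyson series yields $\cU$. The two energies above agree at $s=1$, and \eqref{pc} follows for $\lambda>0$.

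For (3) we follow \cite{KP}. Put $\chi=(N-1)^{-1}\sum_{j\ge2}\wt V_{1j}$. By \eqref{center} and $\partial_sq=-i[h,q]$,
$$
\frac d{ds}\|q_1W\|^2=\frac\lambda s\langle W,i[\chi,q_1]W\rangle\le\frac{2|\lambda|}s\|q_1W\|\,\|\chi p_1W\|.
$$
By Lemma \ref{variance} the right side is at most $Cs^{-1}M(\|q_1W\|^2+N^{-1})$. Now apply Gronwall's inequality.
\end{proof}

We shall also use the continuity equation
\begin{equation}\label{cont}
\partial_s\sigma=-s^{-2}\nabla\cdot\mathbf j,\qquad\mathbf j={\rm Im}(\bar w\nabla w),\qquad\|\mathbf j\|_{L^1}\le\|\nabla w\|.
\end{equation}

\section{Time decay}
The part of the interaction which is not absorbed by the phase is
$$
R=\lambda s^{-1}V-\partial_s\theta.
$$

\begin{lm}\label{phase}
We have $0\le v_s\le V$, $|\nabla v_s|\le|y|^{-2}$ and
\begin{gather*}
\|V-v_s\|\lesssim s^{-1/12},\qquad\|\nabla(V-v_s)\|_{L^1}\lesssim s^{-1/6},\qquad\|\nabla^n\theta\|_{L^\infty}\le C_n\ell s^{(n+1)/6},\\
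\|R\|\lesssim\bl s^{-13/12},\qquad\|R\|_{H^{1/4}}\lesssim\bl s^{-25/24}\lesssim\ep(s).
\end{gather*}
\end{lm}

\begin{proof}
Let $L=s^{1/6}$ and $\rho=V-\langle\cdot\rangle^{-1}$. Then $\rho\in H^{1/4}$, $\nabla\rho\in L^1$ and
$$
v_s=L\langle Ly\rangle^{-1},\qquad V-v_s=L\rho(Ly),\qquad R=\frac{\lambda L}s\Big(\rho(Ly)-\frac\ell6\langle Ly\rangle^{-3}\Big).
$$
All bounds follow by scaling. In particular, $\|Lf(L\cdot)\|_{H^a}\le L^{a-1/2}\|f\|_{H^a}$ for $a\ge0$.
\end{proof}

\begin{prop}\label{decay}
Assume {\rm(D)}. Then
\begin{equation}\label{Ha}
\|\cU(s)^{\pm1}\|_{H^a\to H^a}\lesssim\bl^a\qquad(0\le a\le2).
\end{equation}
Set $\Omega(s)=e^{i\lambda\ell\Phi(s)}\cU(s)$. There is a unitary operator $\Omega_+$ such that $\Omega(s)\to\Omega_+$ and $\Omega(s)^*\to\Omega_+^*$ strongly.
\end{prop}

\begin{proof}
The density $\sigma$ is bounded in $L^1\cap L^\infty$, so $\Phi$, $\nabla\Phi$ and $\Delta\Phi=-4\pi\sigma$ are bounded in $L^\infty$. A solution of $i\partial_sf=hf$ therefore satisfies
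$$
\Big|\frac d{ds}\|\nabla f\|\Big|\lesssim s^{-1}\|f\|,\qquad\Big|\frac d{ds}\|\Delta f\|\Big|\lesssim s^{-1}\|f\|_{H^1}.
$$
Integration in either direction and interpolation give \eqref{Ha}. Since $\nabla V\in L^{6/5}+L^\infty$, it follows from \eqref{cont} that
$$
\|\partial_s\Phi\|_{L^\infty}\lesssim s^{-2}(\|\mathbf j\|_{L^1}+\|\mathbf j\|_{L^6})\lesssim s^{-2}\bl^2.
$$
For $f\in H^2$ we have
\begin{align*}
\partial_s\Omega f&=ie^{i\lambda\ell\Phi}\big(\lambda\ell\partial_s\Phi+\tfrac1{2s^2}\Delta\big)\cU f,\\
\partial_s\Omega^*f&=-i\,\cU^*\big(\lambda\ell\partial_s\Phi+\tfrac1{2s^2}\Delta\big)e^{-i\lambda\ell\Phi}f.
\end{align*}
Both are $O(s^{-2}\bl^3\|f\|_{H^2})$ in $L^2$. By density, $\Omega(s)$ and $\Omega(s)^*$ converge strongly. The limits are isometries adjoint to each other, hence unitary.
\end{proof}

Under (R) we use \cite[Theorem 3]{Xi} with zero external potential. After complex conjugation and an affine change of time, it reads as follows. \emph{If $\lambda>0$, $u_0\in H^1$ and $xu_0\in L^2$, then there is $w_+\in L^2$ such that}
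\begin{equation}\label{xie}
e^{i\lambda\ell\Phi_+}w(s)\to w_+\;\mbox{ in }L^2,\qquad\Phi_+=V*|w_+|^2.
\end{equation}

\begin{cor}\label{onebody}
Assume {\rm(R)} or {\rm(D)}. In the latter case put $w_+=\Omega_+w_0$. Then $g(s)\to w_+$ in $L^2$. If $\cB$ is a ball, $1\le S\le s$, and $v$ is $V$ or $v_s$, then
\begin{equation}\label{freeze}
\|v*(\sigma(s)-\sigma(S))\|_{L^1(\cB)}\le C_\cB S^{-1/2}.
\end{equation}
\end{cor}

\begin{proof}
In both cases $\|\nabla w(r)\|\lesssim r^{1/2}$. So \eqref{freeze} follows from \eqref{cont} and $|\nabla v|\le|y|^{-2}$. Also $\sigma(s)\to\sigma_+$ in $L^1$, whence $\|\Phi(s)-\Phi_+\|_{L^1(\cB)}\le C_\cB s^{-1/2}$. By Lemma \ref{phase}, the three phases $\theta*\sigma$, $\lambda\ell\Phi$ and $\lambda\ell\Phi_+$ then differ by $o(1)$ in $L^1_{loc}$. The convergence of $g$ follows from \eqref{xie} or from Proposition \ref{decay}.
\end{proof}

\section{Weighted Energy Estimate}
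In this section we assume (D) and write $\cJ=\cU(s)^{\otimes N}J_N$. This map intertwines the two operators called $\cN$.

\begin{prop}[Norm approximation]\label{norm}
There are unit vectors $\xi(s),\xi_+\in\cF$, independent of $N$, and real numbers $\omega_N(s)$ such that
\begin{gather}
\sup_{s\ge1}\|(\cN+1)^m\xi(s)\|<\infty\;\mbox{ for all }m,\qquad\lim_{s\to\infty}\xi(s)=\xi_+,\label{moments}\\
\sup_{s\ge1}\big\|e^{i\wt\Theta}W(s)-e^{i\omega_N(s)}\cJ\xi(s)\big\|\lesssim N^{-1/18}.\label{normapp}
\end{gather}
In the state $\xi_+$, each $\phi(f)$ with $f\in\fh$ has a Gaussian law of mean zero and variance $\|\phi(f)\xi_+\|^2\sim\|f\|^2$.
\end{prop}

We first compute the equation of $F=e^{i\wt\Theta}W$.

\begin{lm}\label{conj}
We have
\begin{equation}\label{F}
i\partial_sF=\Big(\sum_jh_j+\mathbb B+\mathcal Z+E_N(s)\Big)F,\qquad\mathbb B=\frac1{N-1}\sum_{i<j}B_{ij},
\end{equation}
where $E_N(s)\in\R$. The two-particle operator $B$ is symmetric, commutes with the exchange of the particles, and satisfies
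\begin{gather}
p_1Bp_1=p_2Bp_2=0,\label{null}\\
B=R(x-y)+m_0+\mathbf m\cdot\nabla_{x,y},\qquad\|m_0\|_{W^{1,\infty}}+\|\mathbf m\|_{W^{2,\infty}}\lesssim\ep.\label{Bform}
\end{gather}
The real multiplication operator $\mathcal Z$ changes $\cN$ by at most three, and
\begin{equation}\label{Z}
\|\mathcal Z(\cN+1)^{-3/2}\|\lesssim\ep N^{-1/2}.
\end{equation}
\end{lm}

\begin{proof}
The conjugation replaces $-i\nabla_j$ by $-i\nabla_j-\nabla_j\wt\Theta$ and adds $-\partial_s\wt\Theta$. Put
\begin{gather*}
\mathbf b(x,y)=\nabla_x\wt\theta(x,y),\qquad c(y,z)=\int\mathbf b(x,y)\cdot\mathbf b(x,z)\sigma(x)\,dx,\\
d(x,y,z)=\mathbf b(x,y)\cdot\mathbf b(x,z)-c(y,z).
\end{gather*}
Since $\int\mathbf b(x,y)\sigma(y)\,dy=0$, both $c$ and $d$ are centered. From $\nabla_j\wt\Theta=(N-1)^{-1}\sum_{i\ne j}\mathbf b(y_j,y_i)$ we get
\begin{equation}\label{square}
\sum_j|\nabla_j\wt\Theta|^2=\frac2{N-1}\sum_{i<j}c_{ij}+\frac1{(N-1)^2}\Big(\sum_{i\ne j}(|\mathbf b|^2-c)_{ij}+\sum_{i,j,l\ {\rm distinct}}d_{ijl}\Big).
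\end{equation}
The function $|\mathbf b|^2-c$ is the sum of a constant, two centered functions of one variable and a centered function of two variables. All of these are bounded by $C\|\mathbf b\|_{L^\infty}^2$. Let $\mathcal Z$ be $(2s^2)^{-1}$ times the last term of \eqref{square}, with the constant left out. Since $s^{-2}\|\mathbf b\|_{L^\infty}^2\lesssim\ep$, Lemma \ref{degenerate} with $m=1,2,3$ gives \eqref{Z}.

Using \eqref{center} for $V$, we arrive at \eqref{F} with
$$
B=\frac\lambda s\wt V-\partial_s\wt\theta+\frac i{2s^2}\big(\Delta_{x,y}\wt\theta+2\nabla_{x,y}\wt\theta\cdot\nabla_{x,y}\big)+\frac c{s^2}.
$$
Take the expectation of $B$ in the state $w$ in the variable $y$. The terms $\wt V$ and $c$, and those with $x$-derivatives, give zero by centering. By \eqref{cont} the others give
$$
-\int\partial_s\wt\theta\,\sigma\,dy-\frac1{s^2}\int\nabla_y\wt\theta\cdot\mathbf j\,dy=-\partial_s\int\wt\theta(x,y)\sigma(y)\,dy=0.
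$$
This and the exchange symmetry prove \eqref{null}. Next,
$$
\frac\lambda s\wt V-\partial_s\wt\theta=\wt R+\theta*\partial_s\sigma(x)+\theta*\partial_s\sigma(y)-2\int(\theta*\partial_s\sigma)\sigma.
$$
Thus \eqref{Bform} follows from the following consequences of Lemma \ref{phase}, \eqref{cont} and \eqref{Ha}:
\begin{align*}
\|R*\sigma\|_{W^{1,\infty}}&\lesssim\|R\|\|\sigma\|_{H^1}\lesssim\bl^2s^{-13/12},&\|\theta*\partial_s\sigma\|_{W^{1,\infty}}&\lesssim\bl^2s^{-3/2},\\
s^{-2}\|\nabla\wt\theta\|_{W^{2,\infty}}&\lesssim\bl s^{-4/3},&s^{-2}\|c\|_{W^{1,\infty}}&\lesssim\bl^2s^{-7/6}.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of \eqref{moments}}
Define a self-adjoint operator $K_1^\circ$ and a symmetric function $K_2^\circ$ by
$$
\langle f,K_1^\circ f'\rangle=\langle f\otimes w,B(w\otimes f')\rangle,\qquad K_2^\circ=B(w\otimes w).
$$
With $\mathbf m=(\mathbf m_x,\mathbf m_y)$, the kernel of $K_1^\circ$ is
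$$
(R(x-y)+m_0)w(x)\bar w(y)+\mathbf m_x\cdot\nabla w(x)\,\bar w(y)-w(x)\nabla_y\cdot(\mathbf m_y\bar w(y)).
$$
In both kernels, the terms containing $m_0$ or $\mathbf m$ are $O(\bl^2\ep)$ in $H^1(\R^6)$. The linear map $R\mapsto R(x-y)w(x)\bar w(y)$ has norm at most $C\|w\|_{L^\infty}\|w\|_{H^1}$ from $H^a(\R^3)$ to $H^a(\R^6)$ for $a=0,1$, and hence for $a=1/4$. The same holds with $w(y)$ in place of $\bar w(y)$. So both kernels are $O(\bl^2\ep)$ in $H^{1/4}$.

Set $K_1=Q\,\cU^*K_1^\circ\,\cU Q$ and $K_2=(Q\,\cU^*)^{\otimes2}K_2^\circ$. These kernels are continuous in $s$ with values in $L^2$, and by \eqref{Ha}
\begin{equation}\label{K}
\|\langle\nabla\rangle^{1/4}K_1\|_{HS}+\|\langle\nabla_x\rangle^{1/4}K_2\|\lesssim\ep_1.
\end{equation}
Let
\begin{equation}\label{H}
\HH=d\Gamma(K_1)+\mathbb A^*+\mathbb A,\qquad\mathbb A^*=\frac12\iint K_2(x,y)a_x^*a_y^*\,dxdy,
\end{equation}
and let $\xi$ solve $i\partial_s\xi=\HH\xi$ with $\xi(1)$ the vacuum. Lemma \ref{quadratic} gives \eqref{moments} and the last assertion of the proposition.

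\subsection{Proof of \eqref{normapp}}
We may take $N$ large. Since $B$ is unbounded, we first cut off the frequencies of $\xi$ at $\Lambda=N^{2/9}$.

\subsubsection{Frequency cutoff}
Let $\Pi$ be the orthogonal projection onto
$$
\fh_\Lambda=\{f\in\fh:\operatorname{supp}\widehat f\subset\{|\eta|\le\Lambda\}\}.
$$
If $I_\Lambda=\mathbf 1(|\nabla|\le\Lambda)$ and $e=I_\Lambda w_0/\|I_\Lambda w_0\|$, then $\Pi=I_\Lambda-P_e$. For $f\in\fh$ we have $\langle I_\Lambda w_0,f\rangle=-\langle w_0,(1-I_\Lambda)f\rangle$. Hence
$$
\|(1-\Pi)f\|\lesssim\|(1-I_\Lambda)f\|\le\Lambda^{-1/4}\|f\|_{H^{1/4}}.
$$
Define $\HH^\Lambda$ and $\xi^\Lambda$ as above, with the kernels $\Pi K_1\Pi$ and $\Pi^{\otimes2}K_2$. By Lemma \ref{quadratic}, $\xi^\Lambda(s)\in\cF(\fh_\Lambda)$, and its moments are bounded uniformly in $s$ and $\Lambda$. From \eqref{K} and the symmetry of the kernels we obtain
\begin{equation}\label{cut}
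\|(\HH-\HH^\Lambda)\xi^\Lambda\|\lesssim\ep_1\Lambda^{-1/4},\qquad\mbox{and so}\qquad\sup_s\|\xi-\xi^\Lambda\|\lesssim\Lambda^{-1/4}.
\end{equation}

\subsubsection{Estimate of the remainder}
We claim that for $\zeta\in\cF(\fh_\Lambda)$
\begin{equation}\label{rem}
\|(\mathbb B+\mathcal Z)\cJ\zeta-\cJ\HH\zeta\|\lesssim\ep_1\Lambda^2N^{-1/2}\|(\cN+1)^2\zeta\|.
\end{equation}
All operators here change $\cN$ by at most three, so by almost orthogonality we may assume that $\cN\zeta=n\zeta$. If $n>N$, then $\cJ\zeta=0$ and $\|\HH\zeta\|\lesssim\ep_1(n+1)\|\zeta\|\le\ep_1N^{-1}(n+1)^2\|\zeta\|$.

Let $n\le N$. The term $\mathcal Z$ is covered by \eqref{Z}. Insert $1=(p_i+q_i)(p_j+q_j)$ on both sides of $B_{ij}$. By \eqref{null}, a nonzero term contains at least one $q_i$ and at least one $q_j$.

({\it Case: two factors $q$}) The terms are $q_ip_jB_{ij}p_iq_j$, $q_iq_jB_{ij}p_ip_j$ and their adjoints. In second quantization each factor $p$ gives an operator $a^*(w)$ or $a(w)$, and $\cJ\zeta$ has exactly $N-n$ particles in the state $w$. The contribution of these terms to $\mathbb B\cJ\zeta$ is therefore
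\begin{align*}
\frac1{N-1}\cJ\Big[(N-n)\,d\Gamma(K_1)&+\sqrt{(N-n)(N-n-1)}\,\mathbb A^*\\
&+\sqrt{(N-n+2)(N-n+1)}\,\mathbb A\Big]\zeta.
\end{align*}
This differs from $\cJ\HH\zeta$ by $O(\ep_1N^{-1}(n+1)^2\|\zeta\|)$.

({\it Case: three or four factors $q$}) By \eqref{Bform} and the embedding $H^2\subset L^\infty$ in one variable,
$$
\|B_{12}f\|\lesssim\ep\big(\|(1-\Delta_1)f\|+\|(1-\Delta_2)f\|\big).
$$
In each variable, $\cJ\zeta$ and its projections by $p_j,q_j$ lie in $\cU(\mathbb Cw_0\oplus\fh_\Lambda)$. By \eqref{Ha}, $B_{12}$ has norm $O(\ep_1\Lambda^2)$ on such vectors. A symmetric vector $F'$ in the spectral subspace $\{\cN\le n+1\}$ satisfies
$$
\|q_1F'\|\le\Big(\frac{n+1}N\Big)^{1/2}\|F'\|,\qquad\|q_1q_2F'\|\le\frac{n+1}N\|F'\|.
$$
The contribution of the present terms to $\mathbb B\cJ\zeta$ is symmetric and lies in this subspace, so it suffices to pair it with such an $F'$. Each term has $q_iq_j$ on one side and at least one $q$ on the other. By symmetry the pairing is at most
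$$
CN\cdot\ep_1\Lambda^2\Big(\frac{n+1}N\Big)^{3/2}\|F'\|\|\zeta\|.
$$
This proves \eqref{rem}.

\subsubsection{Conclusion}
Let $\omega_N=-\int_1^sE_N$ and $F^\Lambda=e^{i\omega_N}\cJ\xi^\Lambda$. Both $F$ and $F^\Lambda$ belong to $C(H^2)\cap C^1(L^2)$, and both equal $w_0^{\otimes N}$ at $s=1$. The operator in \eqref{F} is symmetric on $H^2$. Hence by \eqref{cut} and \eqref{rem}
$$
\|F(s)-F^\Lambda(s)\|\le\int_1^\infty\|(\mathbb B+\mathcal Z)\cJ\xi^\Lambda-\cJ\HH^\Lambda\xi^\Lambda\|\,dr\lesssim\Lambda^2N^{-1/2}+\Lambda^{-1/4}.
$$
Each of the last two terms equals $N^{-1/18}$. Together with \eqref{cut} this gives \eqref{normapp}. \qed

\section{Modified scattering}
We now prove Theorem \ref{main1}. By \eqref{center}, $G$ equals $(e^{i\theta*\sigma})^{\otimes N}e^{i\wt\Theta}W$ up to a scalar phase. Thus
\begin{equation}\label{delta}
\delta_N(s):=1-\langle g,\gamma_G^{(1)}g\rangle=\|q_1e^{i\wt\Theta}W\|^2.
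\end{equation}
In view of \eqref{trace}, we have to show that $\sup_s\delta_N(s)\to0$. The other assertions then follow from Corollary \ref{onebody} and from $|G|=|W|$, $|g|=|w|$.

Under (D), Proposition \ref{norm} and $\|q_1\cJ\xi\|^2\le N^{-1}\langle\xi,\cN\xi\rangle$ give $\delta_N\lesssim N^{-1/9}$. Under (R) no pointwise decay is available, and we use the following instead.

\begin{prop}\label{cauchy}
Assume {\rm(R)}, and let $\psi\in C_0^\infty(\R^3)$ with $\|\psi\|=1$. Then, uniformly in $N$,
$$
\Big|\frac d{ds}\langle\psi,\gamma^{(1)}_{G(s)}\psi\rangle\Big|\le C_\psi\,\ep(s).
$$
\end{prop}

\begin{proof}
With $D_j=-i\nabla_j-\nabla_j\Theta$, we have
$$
i\partial_sG=\frac1{2s^2}\sum_jD_j^2G+\frac1{N-1}\sum_{i<j}R(y_i-y_j)G.
$$
Let $\pi=(P_\psi)_1$. The pairs which do not contain the first particle commute with $\pi$, and $\langle\pi D_jG,D_jG\rangle$ is real. Therefore
$$
\Big|\frac d{ds}\langle G,\pi G\rangle\Big|\le\frac1{s^2}\sum_j\|[D_j,\pi]\|\,\|D_jG\|+2\|R(y_1-y_2)\pi\|.
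$$
Here $\|D_jG\|=\|\nabla_jW\|\lesssim s^{1/2}$ by \eqref{pc}. For $j\ge2$ only one summand of $\nabla_j\Theta$ depends on $y_1$. Hence
$$
\|[D_1,\pi]\|\lesssim\|\nabla\psi\|+\|\nabla\theta\|_{L^\infty},\qquad\|[D_j,\pi]\|\lesssim N^{-1}\|\nabla\theta\|_{L^\infty}\quad(j\ge2).
$$
Finally, $\|R(y_1-y_2)\pi\|\le\|R\|\|\psi\|_{L^\infty}$. By Lemma \ref{phase} the total is at most $C_\psi\bl(s^{-7/6}+s^{-13/12})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} under {\rm(R)}]
Given $\eta>0$, take $\psi$ as above with $\|\psi-w_+\|<\eta$. Choose $S$ so that $C_\psi\int_S^\infty\ep<\eta$ and $\|g(s)-\psi\|<2\eta$ for $s\ge S$. For such $s$,
$$
|\langle g,\gamma_G^{(1)}g\rangle-\langle\psi,\gamma_G^{(1)}\psi\rangle|\le4\eta,
$$
and Proposition \ref{cauchy} yields $\delta_N(s)\le\delta_N(S)+9\eta$. On the fixed interval $[1,S]$, \eqref{delta}, \eqref{dress} and \eqref{pickl} give $\delta_N\le C_S/N$. So $\limsup_N\sup_s\delta_N(s)\le9\eta$, and $\eta$ is arbitrary.
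\end{proof}

\section{Lifetime of the condensate}
In this section we prove Theorem \ref{main2}. Unless another time is indicated, everything is evaluated at $s=s_N$. Let $(Y_1,\dots,Y_N)$ be random points with joint density $|W|^2$, and let $\E_N$ be the corresponding expectation. For fixed $k$ define the random phase
$$
Z_N(y)=\frac1{N-1}\sum_{j>k}\theta(y-Y_j).
$$

\begin{lm}\label{rep}
Let $s_N\to\infty$. If $k\ge2$, suppose also that $\ell=o(N)$. Then
$$
\Tr\big|\gamma_W^{(k)}-\E_NP^{\otimes k}_{e^{-iZ_N}w_+}\big|\to0.
$$
\end{lm}

\begin{proof}
Write $P_{w_+}^{\otimes k}G=w_+^{\otimes k}\otimes G'$. By Theorem \ref{main1},
\begin{equation}\label{factor}
\|G-w_+^{\otimes k}\otimes G'\|\to0.
\end{equation}
By the Cauchy--Schwarz inequality, $|G'|^2$ is at most the density of $(Y_{k+1},\dots,Y_N)$. Their difference therefore tends to zero in $L^1$. Now
$$
\Theta=\sum_{i\le k}Z_N(y_i)+\frac1{N-1}\sum_{i<j\le k}\theta(y_i-y_j)+\Theta',
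$$
where $\Theta'$ does not depend on $y_1,\dots,y_k$ and drops out of the partial trace. The middle sum is absent if $k=1$. Otherwise it tends to zero almost everywhere, and can be omitted by dominated convergence. Inserting \eqref{factor} in $W=e^{-i\Theta}G$ gives the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main2} (1)}
Here $k=1$ and $\gamma=\gamma_W^{(1)}$. Let $T_bf=f(\cdot-b)$, which is a Galilean boost in the original variables. For fixed $a\in\R^3$ we take $b=a/\ell$. Since $T_b^{\otimes N}$ commutes with the flow \eqref{W}, for large $N$ we have
\begin{equation}\label{boost}
|\langle W,T_b^{\otimes N}W\rangle|=|\langle w_0,T_bw_0\rangle|^N\ge(1-|b|^2\|\nabla w_0\|^2)^{N/2}.
\end{equation}
The following proposition turns this information into loss of condensation.

\begin{prop}\label{loss}
Let $s_N\to\infty$, and suppose that
\begin{equation}\label{inv}
\Tr|T_{a/\ell}\,\gamma\,T_{a/\ell}^*-\gamma|\to0\quad\mbox{for every }a\in\R^3.
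\end{equation}
Then $\|\gamma\|_{HS}\to0$.
\end{prop}

\begin{proof}
Let $\mu_a=e^{i\lambda a\cdot\nabla\Phi_+}$. We first show, without using \eqref{inv}, that
\begin{equation}\label{shift}
\|(T_b)_1W-\mu_a(y_1)W\|\to0.
\end{equation}
Since $b\to0$, \eqref{factor} gives $(T_b)_1G=G+o(1)$. Hence
$$
(T_b)_1W=\exp\Big(\frac i{N-1}\sum_{j\ge2}f_N(y_1-y_j)\Big)W+o(1),
$$
where
$$
f_N(y)=\theta(y)-\theta(y-b)=\lambda\int_0^1a\cdot\nabla v_s(y-rb)\,dr.
$$
By Lemma \ref{phase} and the continuity of translations, $f_N\to f:=\lambda a\cdot\nabla V$ in $L^1+L^\infty$. We claim that for every ball $\cB$
\begin{equation}\label{lln}
\E_N\Big\|\frac1{N-1}\sum_{j\ge2}f_N(\cdot-Y_j)-f*\sigma_+\Big\|_{L^1(\cB)}\to0.
\end{equation}
Suppose that $f_N$ and $f$ are both replaced by a fixed bounded function $f^\flat$. Then \eqref{lln} follows by expanding the second moment, because the law of $(Y_2,Y_3)$ tends to $\sigma_+^{\otimes2}$ in $L^1$. The replacement costs at most
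$$
C_\cB\big(\|f_N-f^\flat\|_{L^1+L^\infty}+\|f-f^\flat\|_{L^1+L^\infty}\big),
$$
whose limit is as small as we wish. This proves \eqref{lln}. It follows that the phase above tends to $\lambda a\cdot\nabla\Phi_+(y_1)$ in measure with respect to $\sigma_+\otimes|G'|^2$. By \eqref{factor} we obtain \eqref{shift}.

Let $\Gamma_N=\E_NP_{e^{-iZ_N}w_+}$. By \eqref{inv}, \eqref{shift} and Lemma \ref{rep}, $\|\mu_a\Gamma_N\bar\mu_a-\Gamma_N\|_{HS}^2\to0$ for every $a$. Averaging over $a$ with the standard Gaussian measure gives
\begin{equation}\label{weight}
\iint\Big(1-e^{-\lambda^2|\nabla\Phi_+(y)-\nabla\Phi_+(y')|^2/2}\Big)|\Gamma_N(y,y')|^2\,dydy'\to0.
\end{equation}
We use the following theorem of \cite{APR}. \emph{If $U\in L^1_{loc}$ and $\Delta U$ is a locally finite measure, then for each $e\in\R^3$ the absolutely continuous part of $\Delta U$ vanishes almost everywhere on $\{\nabla U=e\}$.} Since $\Delta\Phi_+=-4\pi\sigma_+$, every level set of $\nabla\Phi_+$ is $\sigma_+$-null. So the weight in \eqref{weight} is positive $\sigma_+^{\otimes2}$-almost everywhere. Moreover $|\Gamma_N|^2\le\sigma_+^{\otimes2}$. The set where the weight is below $\eta$ thus contributes $o(1)$ to $\|\Gamma_N\|_{HS}^2$ as $\eta\to0$, uniformly in $N$. On its complement we use \eqref{weight}. Therefore $\|\Gamma_N\|_{HS}\to0$, and Lemma \ref{rep} finishes the proof.
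\end{proof}

({\it Case: $\tau=\infty$}) Here $N|b|^2\to0$, so the overlap \eqref{boost} tends to one. Taking partial traces gives \eqref{inv}, and hence $\|\gamma\|\to0$.

({\it Case: $0<\tau<\infty$}) For each $a$, the overlap \eqref{boost} is eventually at least some $c_a>0$. Suppose that $\|\gamma\|\to1$ along a subsequence, and let $\varphi_N$ be a normalized eigenvector for the largest eigenvalue. For every fixed $m$ we have $W=P_{\varphi_N}^{\otimes m}W+o(1)$, so
$$
c_a\le|\langle\varphi_N,T_b\varphi_N\rangle|^m+o(1).
$$
Since $m$ is arbitrary, $|\langle\varphi_N,T_b\varphi_N\rangle|\to1$. As $\Tr|\gamma-P_{\varphi_N}|\to0$, this gives \eqref{inv}. Proposition \ref{loss} then yields $\|\gamma\|\to0$ along the subsequence, a contradiction. \qed

\subsection{Proof of Theorem \ref{main2} (2)}
Under (D), apply \eqref{dress} to $\cJ\xi$ and use Proposition \ref{norm}. This gives
$$
\|q_1W(s)\|\lesssim N^{-1/18}+N^{-1/2}\log s\qquad(s\ge1),
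$$
and \eqref{trace} proves the claim.

Now assume (R) and $\ell\lesssim\log N$. Fix $K\ge1$ and put $S=K\log^2N$. By \eqref{pc} and the Cauchy--Schwarz inequality, $\int_1^S\|\nabla w\|\,dr/r=o(\sqrt S)$. Thus \eqref{pickl} gives
\begin{equation}\label{early}
\sup_{1\le r\le S}\|q_1W(r)\|^2\le N^{-1+o(1)}.
\end{equation}
This settles the case of bounded $s_N/\log^2N$. Passing to subsequences, we may assume that $s_N/\log^2N\to\infty$, so that eventually $s=s_N>S$.

For a ball $\cB$ and $S\le r\le s$, set
$$
\mathcal E(r)=\int_\cB\int_{\R^{3N}}\Big|\frac1{N-1}\sum_{j\ge2}v_s(y-y_j)-(v_s*\sigma(S))(y)\Big|\,|W(r)|^2\,dy_1\cdots dy_N\,dy.
$$
Write $v_s$ as $\min(v_s,N^{1/6})$ plus a function of $L^1$ norm $O(N^{-1/3})$. Lemma \ref{degenerate} with $m=1$, applied to the bounded part, and \eqref{early} give $\mathcal E(S)\le C_\cB N^{-1/3+o(1)}$. The factor in front of $|W(r)|^2$ is a bounded Lipschitz function of the $y_j$. So the continuity equation of \eqref{W} and \eqref{pc} imply
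$$
|\mathcal E'(r)|\le r^{-2}\sup_z\|\nabla v_s(\cdot-z)\|_{L^1(\cB)}\|\nabla_2W(r)\|\le C_\cB r^{-3/2}.
$$
Combining this with \eqref{freeze}, we get for $k=1$
$$
\E_N\|Z_N-\theta*\sigma\|_{L^1(\cB)}\le C_\cB\,\ell\,\big(N^{-1/3+o(1)}+S^{-1/2}\big)\le C_{\cB,A}K^{-1/2}+o(1).
$$
Since $K$ is arbitrary, the left side tends to zero. As $w=e^{-i\theta*\sigma}g$ and $g\to w_+$, it follows that $\E_N\|e^{-iZ_N}w_+-w\|\to0$. Lemma \ref{rep} and \eqref{trace} now give \eqref{mf}. \qed

\subsection{Proof of Theorem \ref{main2} (3)}

\subsubsection{The Gaussian field}
Under (D) we have $w_+\in L^\infty$. For a real linear combination $f$ of the functions $V(y-\cdot)$, put
$$
h_f=\Omega_+^*\Big[\Big(f-\int f\sigma_+\Big)w_+\Big]\in\fh,\qquad\mathcal Q(f)=\|\phi(h_f)\xi_+\|^2.
$$
This is a nonnegative quadratic form. By Proposition \ref{norm} it is comparable to $\|h_f\|^2$, which is the variance of $f$ under $\sigma_+$. Let $X$ be the Gaussian field of mean zero with
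$$
\E\Big(\sum_ic_iX(y_i)\Big)^2=\mathcal Q\Big(\sum_ic_iV(y_i-\cdot)\Big).
$$
Since $\|V(y-\cdot)-V(y'-\cdot)\|^2=4\pi|y-y'|$, Kolmogorov's criterion provides a continuous version of $X$.

\subsubsection{Central limit theorem}
Fix points $y_i,y_i'$ for $1\le i\le k$, and put
$$
f_N=\sum_{i\le k}\big(v_s(y_i-\cdot)-v_s(y_i'-\cdot)\big).
$$
Let $f$ be the same sum with $V$ in place of $v_s$. Then $f_N\to f$ in $L^2$. We claim that
\begin{equation}\label{clt}
\sqrt N\Big(\frac1{N-1}\sum_{j>k}f_N(Y_j)-\int f_N\sigma\Big)
\end{equation}
converges in law to a Gaussian of mean zero and variance $\mathcal Q(f)$.

Phases do not affect densities. So by Proposition \ref{norm} we may replace $|W|^2$ by $|\Omega(s)^{\otimes N}J_N\xi_+|^2$, with an error $o(1)$ in $L^1$. The set $O_N=\{|f_N|>N^{2/5}\}$ satisfies
$$
|O_N|\lesssim N^{-6/5},\qquad\int_{O_N}|f_N|\lesssim N^{-4/5}.
$$
For an operator $A\ge0$ one has $A\le2P_{w_0}AP_{w_0}+2QAQ$. Thus, for the new density, the expected number of points in $O_N$ is at most
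$$
2N\int_{O_N}\sigma+2\big\langle\xi_+,d\Gamma\big(Q\Omega(s)^*\mathbf 1_{O_N}\Omega(s)Q\big)\xi_+\big\rangle.
$$
The first term is $O(N^{-1/5})$. The second tends to zero by dominated convergence, since $\mathbf 1_{O_N}\Omega(s)\to0$ strongly and $\langle\xi_+,\cN\xi_+\rangle<\infty$.

We may therefore replace $f_N$ by $f_N^\flat=f_N\mathbf 1_{O_N^c}$. Up to the factor $N/(N-1)$ and an error $O(N^{-1/10})$, \eqref{clt} then equals $N^{-1/2}\sum_{j\le N}(f_N^\flat(Y_j)-\int f_N^\flat\sigma)$. Set
$$
A_N=\Omega(s)^*\Big(f_N^\flat-\int f_N^\flat\sigma\Big)\Omega(s).
$$
Then $\langle w_0,A_Nw_0\rangle=0$ and $\|A_N\|\lesssim N^{2/5}$. We have $f_N^\flat\to f$ in $L^2$, while $\Omega(s)w_0$ is bounded in $L^\infty$ and tends to $w_+$ in $L^2$. Together with Proposition \ref{decay}, this shows that $A_Nw_0\to h_f$. The claim follows from Lemma \ref{fock} and the last assertion of Proposition \ref{norm}.

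\subsubsection{Convergence of the density matrices}
The kernel of $\E_NP^{\otimes k}_{e^{-i(Z_N-\theta*\sigma)}w_+}$ at the points $y_i,y_i'$ is $\prod_iw_+(y_i)\overline{w_+(y_i')}$ times the characteristic function of \eqref{clt} at $-\lambda\ell/\sqrt N$. The latter factor tends to
$$
e^{-\lambda^2\tau^2\mathcal Q(f)/2}=\E\exp\Big(-i\lambda\tau\sum_i\big(X(y_i)-X(y_i')\big)\Big).
$$
By dominated convergence, these operators tend to $\E P^{\otimes k}_{e^{-i\lambda\tau X}w_+}$ in Hilbert--Schmidt norm. They and their limit are nonnegative with trace one, so the convergence holds in trace norm. Finally, conjugate by $(e^{-i\theta*\sigma})^{\otimes k}$ and use Lemma \ref{rep} and $\|e^{-i\theta*\sigma}w_+-w\|\to0$. This proves \eqref{random}. \qed

\section{Appendix}

\begin{lm}\label{degenerate}
Let $d$ be a bounded $m$-particle operator with $p_ld\,p_l=0$ for $1\le l\le m$, for example a bounded centered function. Let $\mathbf d$ be the sum of $d_{j_1\cdots j_m}$ over any set of $m$-tuples of distinct indices. Then for every real $a$
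$$
\|(\cN+1)^{-a}\,\mathbf d\,(\cN+1)^{a-m/2}\|\le C_{m,a}N^{m/2}\|d\|.
$$
\end{lm}

\begin{proof}
For $I\subset\{1,\dots,m\}$, let $q_I$ and $p_I$ be the corresponding products of projections. The assumption gives
$$
d=\sum_Iq_Ip_{I^c}\,d=\sum_Iq_Ip_{I^c}\,d\,q_{I^c}.
$$
If $F$ lies in the spectral subspace $\{\cN\le n\}$, the sum of $\|\prod_{l\in I}q_{j_l}F\|^2$ over all tuples is at most $N^{m-|I|}n^{|I|}\|F\|^2$. For $F,F'$ in this subspace, the Cauchy--Schwarz inequality therefore gives
$$
|\langle F',\mathbf dF\rangle|\le2^m(Nn)^{m/2}\|d\|\|F'\|\|F\|.
$$
Since $\mathbf d$ changes $\cN$ by at most $m$, the lemma follows by almost orthogonality.
\end{proof}

\begin{lm}\label{variance}
Let $F$ be symmetric with $\|F\|\le1$, and let $f$ be real and even with $|f|\le V$. Then
\begin{gather}
\Big\|\frac1{N-1}\sum_{j\ge2}\wt f_{1j}\,p_1F\Big\|\lesssim M\big(\|q_1F\|+N^{-1/2}\big),\label{var}\\
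\|q_1e^{\pm i\wt\Theta}F\|\lesssim(1+\ell M)\big(\|q_1F\|+N^{-1/2}\big).\label{dress}
\end{gather}
\end{lm}

\begin{proof}
The function $e(z,z')=\int\wt f(y,z)\wt f(y,z')\sigma(y)\,dy$ is centered and bounded by $16M^2$. The square of the left side of \eqref{var} equals
$$
(N-1)^{-2}\sum_{j,l\ge2}\langle p_1F,e(y_j,y_l)p_1F\rangle.
$$
The terms with $j=l$ contribute $O(M^2/N)$. By Lemma \ref{degenerate} with $m=2$ and $a=1/2$, the others contribute at most $CM^2N^{-1}\langle F,(\cN+1)F\rangle$. Since $\langle F,\cN F\rangle=N\|q_1F\|^2$, we get \eqref{var}.

Let $\chi=(N-1)^{-1}\sum_{j\ge2}\wt\theta_{1j}$. Then $\wt\Theta-\chi$ commutes with $q_1$, so
$$
\|q_1e^{\pm i\wt\Theta}F\|\le\|q_1F\|+\|q_1(e^{\pm i\chi}-1)p_1F\|\le\|q_1F\|+\|\chi p_1F\|.
$$
Now use \eqref{var} with $f=v_s$.
\end{proof}

The next lemma is a standard fact on quadratic Hamiltonians (see \cite{GV, LNS}). We include the argument because the time interval is infinite.

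\begin{lm}\label{quadratic}
Let $\HH(s)$ be of the form \eqref{H} on the Fock space over a closed subspace of $L^2$, with $K_1$ self-adjoint and $K_2$ symmetric. Assume that the kernels are continuous in $L^2$ and that $\kappa=\|K_1\|_{HS}+\|K_2\|$ is integrable on $[1,\infty)$. Then $i\partial_s\xi=\HH\xi$, with $\xi(1)$ the vacuum, has a unique solution such that $(\cN+1)^m\xi$ is $C^1$ for all $m$. It satisfies
$$
\|\xi(s)\|=1,\qquad\|(\cN+1)^m\xi(s)\|\le\exp\Big(C_m\int_1^\infty\kappa\Big),
$$
and converges in these norms to some $\xi_+$. In the state $\xi_+$, $\phi(f)$ is Gaussian with mean zero and variance comparable to $\|f\|^2$.
\end{lm}

\begin{proof}
The operator $\HH$ changes $\cN$ by at most two and has norm $O(\kappa(n+1))$ on the $n$-particle sector. Hence
$$
|\langle\zeta,[\HH,(\cN+1)^{2m}]\zeta\rangle|\le C_m\kappa\|(\cN+1)^m\zeta\|^2.
$$
The same holds for the bounded generators $\HH_n=\mathbf 1_{\cN\le n}\HH\mathbf 1_{\cN\le n}$. By Gronwall's inequality their solutions obey the stated bounds, uniformly in $n$. Since $\|(\HH-\HH_n)\zeta\|\lesssim\kappa n^{-1}\|(\cN+1)^2\zeta\|$, these solutions form a Cauchy sequence, uniformly in $s$. By interpolation this is true in every weighted norm, and the limit is the required solution. Uniqueness follows from the symmetry of $\HH$. The limit $\xi_+$ exists because $\|(\cN+1)^m\partial_s\xi\|\lesssim\kappa$.

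Let $f(s)$ solve the real linear equation $i\partial_sf=K_1f-K_2\bar f$, where $K_2$ acts as an integral kernel. The coefficients are integrable. So the value $f(\infty)$ may be prescribed, and $\|f(1)\|\sim\|f(\infty)\|$. The canonical commutation relations give $\partial_s\phi(f)+i[\HH,\phi(f)]=0$. Thus every moment $\langle\xi(s),\phi(f(s))^n\xi(s)\rangle$ is constant. At $s=1$ these are the moments of a Gaussian of mean zero and variance $\|f(1)\|^2$, and they determine the law.
\end{proof}

\begin{lm}\label{fock}
Let $A_N$ be bounded self-adjoint operators on $L^2(\R^3)$ with $\langle w_0,A_Nw_0\rangle=0$, $\|A_N\|=o(\sqrt N)$ and $A_Nw_0\to f$. Put $\mathcal S_N=N^{-1/2}\sum_j(A_N)_j$. Then for $\xi\in\cF$ and $r\in\R$
$$
\langle J_N\xi,e^{ir\mathcal S_N}J_N\xi\rangle\to\langle\xi,e^{ir\phi(f)}\xi\rangle.
$$
\end{lm}

\begin{proof}
With $\nu_N=(1-\cN/N)_+^{1/2}$, the definition of $J_N$ gives
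$$
J_N^*\mathcal S_NJ_N=a^*(A_Nw_0)\nu_N+\nu_Na(A_Nw_0)+N^{-1/2}d\Gamma(QA_NQ)\mathbf 1_{\cN\le N}.
$$
These bounded self-adjoint operators converge to $\phi(f)$ on vectors with finitely many particles, which form a core for $\phi(f)$. Convergence on a common core implies strong convergence of the unitary groups \cite[Theorems VIII.21 and VIII.25]{ReS}. It remains to note that $J_N^*e^{ir\mathcal S_N}J_N=e^{irJ_N^*\mathcal S_NJ_N}\mathbf 1_{\cN\le N}$.
\end{proof}

\end{document}
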